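\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\acts}{\curvearrowright}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Int}{\operatorname{int}}

\title[Comparison on arbitrary compact spaces]{Comparison for Actions of Amenable Groups on Arbitrary Compact Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
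\begin{abstract}
We show that every action of a discrete amenable group on a compact Hausdorff space has dynamical comparison. The space may have infinite dimension, the action need be neither minimal nor free, and there is no further condition on the group. This removes zero-dimensionality from the comparison theorem of Glasner and Liu.

It follows that a free action of a countably infinite amenable group on a compact metrizable space is almost finite exactly when it has the small boundary property. If such an action is also minimal, its crossed product is $\mathcal Z$-stable.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Dynamical comparison asks whether invariant measures decide when one set can be cut into pieces and moved inside another. Glasner and Weiss proved that they do for minimal homeomorphisms of the Cantor set \cite{GW}. Downarowicz and Zhang treated zero-dimensional actions of groups of locally subexponential growth \cite{DZ}. The growth condition was recently removed in \cite{GL}.

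\begin{theorem*}[Glasner--Liu]
Every action of a countably infinite discrete amenable group on a compact Hausdorff zero-dimensional space has dynamical comparison.
\end{theorem*}

The aim of this paper is to remove the condition on the space as well. Let $\Gamma\acts X$ be an action on a compact Hausdorff space, and let $\cM_\Gamma(X)$ be the set of invariant regular Borel probability measures. For a closed set $A$ and an open set $B$, write $A\prec B$ if there are open sets $O_1,\dots,O_n$ covering $A$ and $g_1,\dots,g_n\in\Gamma$ such that the sets $g_iO_i$ are pairwise disjoint subsets of $B$. Following Kerr \cite{Kerr}, the action has \emph{dynamical comparison} if
\[
 \mu(A)<\mu(B)\quad\text{for every }\mu\in\cM_\Gamma(X)
 \quad\Longrightarrow\quad A\prec B
\]
for all closed $A$ and open $B$.

In arbitrary dimension, Naryshkin proved comparison for minimal actions of groups of polynomial growth \cite{Nar}. For general amenable groups, \cite{GL} together with the work of Kerr and Szab\'o \cite{KS} covers free actions with the topological small boundary property. The method of \cite{GL} has been extended to amenable ample groupoids by Elek and Tim\'ar \cite{ET} and by Liu, Ma and Wu \cite{LMW}; there the unit space is again zero-dimensional. The expectation that comparison is automatic for free minimal actions of amenable groups is recorded in \cite{Gar}. We prove it for all actions.

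\begin{maintheorem}\label{thm:A}
Every action of a discrete amenable group on a compact Hausdorff space has dynamical comparison.
\end{maintheorem}

The proof has two new ingredients. The first replaces the implication $3a\le2b\Rightarrow a\le b$ on which \cite{GL} rests. In positive dimension the pieces of a cover must overlap, and every overlap takes up extra room in the target. We show that the total cost can be confined to the set where a generating function is nonzero. Below, $\prec$ is extended to integer-valued functions by working with several copies of $X$; see Subsection~\ref{subsec:subeq}.

\begin{maintheorem}\label{thm:B}
Let $\Gamma\acts X$ be as in Theorem~\ref{thm:A}. Let $f:X\to[0,\infty)$ be a continuous function whose translates separate points, and put $D=\{f>0\}$. If $a,b:X\to\Z_{\ge0}$ are bounded, $a$ is upper semicontinuous and $b$ is lower semicontinuous, then
\[
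 3a\prec2b\quad\Longrightarrow\quad a\prec b+\one_D.
\]
\end{maintheorem}

The error stays bounded when the theorem is iterated, because earlier errors are halved at each step. Applied in a suitable factor, this proves $A\prec B$ whenever some open set meets every orbit and has closure of sufficiently small measure (Proposition~\ref{prop:sparse}). For a minimal action on an infinite space, a small neighbourhood of a point will do. In general no such set exists, for instance if there is a fixed point. The second ingredient produces one from a much weaker structure.

Suppose that $\Gamma$ is generated by a finite symmetric set $S\ni1_\Gamma$. Call a continuous map $\theta:X\to\R/k\Z$ \emph{Lipschitz} if $\theta(sx)$ is within distance $1$ of $\theta(x)$ for all $s\in S$ and $x\in X$. Call $x$ \emph{ascending} if $\theta(sx)=\theta(x)+1$ for some $s\in S$.

\begin{maintheorem}\label{thm:C}
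For every $\varepsilon>0$ there is an integer $k\ge3$ with the following property. Let $\Gamma\acts X$ and $S$ be as above, and let $\theta:X\to\R/k\Z$ be Lipschitz. Suppose that every orbit contains a point $z$ such that all points of $S^{2k}z$ are ascending. Then there is a closed set $K\subseteq X$ whose interior meets every orbit and which satisfies $\mu(K)<\varepsilon$ for every $\mu\in\cM_\Gamma(X)$.
\end{maintheorem}

To deduce Theorem~\ref{thm:A}, we first match $A$ into $B$ greedily until the unmatched parts are far apart along orbits. The distance to the unmatched part of $A$, read modulo $k$, then satisfies the hypothesis of Theorem~\ref{thm:C} on arbitrarily large regions around that part. A compactness argument finishes the proof.

We use several ideas from earlier work. The three-to-two strategy, the separate treatment of trees and cycles, and the packing of a remainder along long paths are due to Glasner and Liu \cite[Sections~3--5]{GL}. The greedy step, and the reservation of a small set to absorb its remainder, come from Naryshkin \cite{Nar}, who builds on \cite{DZ}. Lemma~\ref{lem:brick} adapts the brick-wall covers in Meyerovitch's work on dynamical dimension \cite{Mey}. The weighted distance in Section~\ref{sec:sparse} is of the kind used for dynamical Voronoi tilings \cite{GLT}. Apart from standard facts, the proofs of Theorems~\ref{thm:A}--\ref{thm:C} are self-contained.

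Recall that an action has the \emph{small boundary property} if $X$ has a basis of open sets whose boundaries are null for every invariant probability measure. For almost finiteness we refer to \cite[Definition~8.2]{Kerr}. The next theorem was obtained in \cite{GL} under the topological small boundary property. By \textup{(i)}, our hypothesis is also necessary for almost finiteness.

\begin{maintheorem}\label{thm:D}
Let a countably infinite discrete amenable group $\Gamma$ act freely on a compact metrizable space $X$.
\begin{enumerate}
\item The action is almost finite if and only if it has the small boundary property.
\item If the action is minimal and has the small boundary property, then $C(X)\rtimes_r\Gamma$ is $\mathcal Z$-stable, has nuclear dimension at most one, and has strict comparison.
\end{enumerate}
\end{maintheorem}

Theorem~\ref{thm:A} also gives almost unperforation in Ma's generalized type semigroup when the target meets every orbit (Corollary~\ref{cor:type}). We do not settle almost unperforation for other targets, and we do not treat amenable actions of nonamenable groups.

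\medskip
\noindent\textbf{Organization.} Section~\ref{sec:prelim} sets up subequivalence of functions and constructs covers with small overlap. Section~\ref{sec:matching} contains two matching constructions. Section~\ref{sec:threetwo} proves Theorem~\ref{thm:B} and derives comparison from the existence of a sparse set. Section~\ref{sec:sparse} proves Theorem~\ref{thm:C}, and Section~\ref{sec:general} proves Theorems~\ref{thm:A} and~\ref{thm:D}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\Gamma$ is a discrete amenable group acting on a nonempty compact Hausdorff space $X$. We write $[n]=\{1,\dots,n\}$, and abbreviate upper and lower semicontinuous to usc and lsc.

\subsection{Invariant measures}

Put $\mu(h)=\int h\,d\mu$ and $(g\cdot h)(x)=h(g^{-1}x)$. An inequality containing an unquantified $\mu$ is meant for every $\mu\in\cM_\Gamma(X)$.

An open set $U$ is \emph{syndetic} if $\Gamma U=X$. Finitely many translates of $U$ then cover $X$, so $\inf_\mu\mu(U)>0$. Conversely, if $\mu(U)>0$ for every $\mu$, then $U$ is syndetic, since every nonempty closed invariant set carries an invariant measure. Amenability also ensures that invariant measures lift along factor maps.

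\begin{lemma}\label{lem:dini}
Let $h:X\to\R$ be bounded and usc, with $\mu(h)<0$.
\begin{enumerate}
\item There is a nonempty finite $F\subseteq\Gamma$ with $\sum_{g\in F}h(gx)<0$ for all $x\in X$.
\item If $h$ is the pointwise infimum of a downward directed family of bounded usc functions $h_\lambda$, then there is one $\lambda$ with $\mu(h_\lambda)<0$ for every $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\mu\mapsto\mu(h)$ is weak* usc on the regular probability measures. If (i) failed, there would be empirical measures along a F\o lner net with nonnegative integral, and a cluster point would contradict the hypothesis. In (ii), regularity gives $\inf_\lambda\mu(h_\lambda)=\mu(h)$. So the open sets $\{\mu:\mu(h_\lambda)<0\}$ form a directed cover of the compact space $\cM_\Gamma(X)$.
\end{proof}

\subsection{Subequivalence of semicontinuous functions}\label{subsec:subeq}

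Let $\Lambda=\Gamma\times\Z$ act on $X\times\Z$ by $(g,i)(x,j)=(gx,i+j)$. All subsets of $X\times\Z$ considered below lie in finitely many \emph{sheets} $X\times\{j\}$. For $K$ compact and $U$ open, write $K\prec U$ if there are compact sets $C_1,\dots,C_n$ covering $K$ and $\tau_1,\dots,\tau_n\in\Lambda$ such that the sets $\tau_iC_i$ are pairwise disjoint subsets of $U$.

By normality, one may use open pieces in place of compact ones. In particular, $K\prec U$ implies that some compact neighbourhood of $K$ is $\prec U$. On a single sheet we recover the relation of the introduction. Composing pieces shows that
\begin{equation}\label{eq:trans}
 K\prec U\ \text{ and }\ C\prec U'\text{ for all compact }C\subseteq U
 \quad\Longrightarrow\quad K\prec U'.
\end{equation}

\begin{lemma}\label{lem:greedy}
Let $\tau\in\Lambda$. If $K\setminus\tau^{-1}U\prec U\setminus\tau K$, then $K\prec U$.
\end{lemma}

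\begin{proof}
Choose a compact neighbourhood $K^+$ of $K\setminus\tau^{-1}U$ with $K^+\prec U\setminus\tau K$. The compact set $K\setminus\Int K^+$ is moved by $\tau$ into $U\cap\tau K$, which has not been used.
\end{proof}

For $E\subseteq X\times\Z$, put $m_E(x)=|\{j:(x,j)\in E\}|$. This function is usc if $E$ is compact and lsc if $E$ is open.

\begin{lemma}\label{lem:sort}
If $m_K\le m_U$, then $K\prec U$. If $K\prec U$, $m_{K_1}\le m_K$ and $m_U\le m_{U_1}$, then $K_1\prec U_1$.
\end{lemma}

\begin{proof}
Replace $(K,U)$ by $(K\setminus\tau^{-1}U,\,U\setminus\tau K)$ successively for $\tau=(1_\Gamma,j)$, where $j$ runs over all differences of sheet indices that occur. No step changes $m_U-m_K$. At the end the two sets have disjoint projections to $X$, so the compact one is empty. Lemma~\ref{lem:greedy} gives the first assertion.

For the second, take a compact neighbourhood $K^+\prec U$ of $K$. By the first assertion, $K_1\prec\Int K^+$, and every compact subset of $U$ is $\prec U_1$. Apply \eqref{eq:trans} twice.
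\end{proof}

A bounded function $a:X\to\Z_{\ge0}$ equals $m_E$ for $E=\{(x,j):1\le j\le a(x)\}$, which is compact if $a$ is usc and open if $a$ is lsc. For $a$ usc and $b$ lsc, we write $a\prec b$ if $K\prec U$ for some compact $K$ and open $U$ with $m_K=a$ and $m_U=b$. By Lemma~\ref{lem:sort}, this does not depend on the representatives, and it persists when $a$ is decreased or $b$ is increased. Functions on either side of $\prec$ will always be bounded and $\Z_{\ge0}$-valued.

\begin{lemma}\label{lem:rules}
Let $a,a',c$ be usc, let $b,b'$ be lsc, and let $g\in\Gamma$.
\begin{enumerate}
\item $a\le b$ implies $a\prec b$, which implies $\mu(a)\le\mu(b)$. If $a\prec b$ and $a'\prec b'$, then $a+a'\prec b+b'$.
\item $a+c\prec b$ if and only if $g\cdot a+c\prec b$.
\item If $a\prec b'$, $b'\le a'$ and $a'+c\prec b$, then $a+c\prec b$.
\item If $E\subseteq X$ is closed and $n\one_E\prec b$, then the same holds for some closed neighbourhood of $E$.
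\item If $(a-g^{-1}\cdot b)_+\prec(b-g\cdot a)_+$, then $a\prec b$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), (ii) and (iv), represent the summands on disjoint sets of sheets. For (iii), there are closed sets $C_i\subseteq X$ and $g_i\in\Gamma$ with $a\le\sum\one_{C_i}$ and $\sum g_i\cdot\one_{C_i}\le b'\le a'$; now use (ii). Part (v) is Lemma~\ref{lem:greedy} with $\tau=(g,0)$, applied to the representatives displayed above.
\end{proof}

We call the passage from $(a,b)$ to $\bigl((a-g^{-1}\cdot b)_+,(b-g\cdot a)_+\bigr)$ the \emph{greedy step along $g$}. It decreases both functions and does not change $b-g\cdot a$. After it, and after any further steps, $a(x)>0$ implies $b(gx)=0$.

\subsection{Covers with small overlap}

Let $f:X\to[0,\infty)$ be continuous. The image $X_f$ of the map $x\mapsto(f(gx))_{g\in\Gamma}$ is a factor of $X$. A subset of $X$ is \emph{$f$-open} if it is the preimage of an open subset of $X_f$. If the translates of $f$ separate points, all open sets are $f$-open.

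\begin{lemma}\label{lem:brick}
Let $\mathcal U_1,\dots,\mathcal U_m$ be covers of $X$ by $f$-open sets, and put $D=\{f>0\}$. There are finite indexed closed covers $\mathcal C_i$ refining $\mathcal U_i$ such that
\[
 \sum_{i=1}^m\Bigl(\sum_{C\in\mathcal C_i}\one_C-1\Bigr)\prec\one_D.
\]
\end{lemma}

\begin{proof}
By compactness there are $g_1,\dots,g_n\in\Gamma$ and $\eta>0$ such that any set on which each $x\mapsto f(g_lx)$ varies by at most $\eta$ lies in a member of every $\mathcal U_i$. Fix $M>\max f$.

For each $i$, build a rooted tree of closed sets with root $X$. For a node $C$ of depth $l-1<n$, choose a finite set $P_C\subseteq(0,M)$ which cuts $[0,M]$ into closed intervals $J$ of length at most $\eta$. The children of $C$ are the sets $\{x\in C:f(g_lx)\in J\}$. Choose the sets $P_C$ pairwise disjoint, over all nodes of all $m$ trees. Let $\mathcal C_i$ be the family of nodes of depth $n$ in the $i$-th tree.

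The indicators of the children of $C$ add up to $\one_C+\one_{E_C}$, where $E_C=\{x\in C:f(g_lx)\in P_C\}$. By telescoping, the function in the statement is $\sum_C\one_{E_C}$. The translates $g_lE_C\subseteq f^{-1}(P_C)$ are pairwise disjoint closed subsets of $D$.
\end{proof}

\section{Matching constructions}\label{sec:matching}

This section provides two tools. The first matches all but a very small remainder. The second chooses one edge at each vertex of a cubic graph, using only local information.

\subsection{Greedy matching with a small remainder}

It is essential below that $p$ is chosen before $q$, and $q$ before $N$.

\begin{proposition}\label{prop:remainder}
Let $a,b:X\to\Z_{\ge0}$ be bounded, with $a$ usc, $b$ lsc and $\mu(a)<\mu(b)$. There is $p\ge1$ such that, for all $q,N\ge1$, there are closed sets $R',R''\subseteq X$ with
\[
 q\one_{R'}\prec p,\qquad N\one_{R''}\prec qp,
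\]
and with $a\one_C\prec b$ for every closed $C$ disjoint from $R'\cup R''$.
\end{proposition}

\begin{proof}
Put $m=\max b$. Lemma~\ref{lem:dini}(i) gives $F$ with $\sum_{g\in F}g^{-1}\cdot(a+m-b)\le m|F|$. With $n=|F|$ and $p=mn$, Lemma~\ref{lem:rules}(ii) yields
\begin{equation}\label{eq:invariant}
 na+n(m-b)\prec p.
\end{equation}
A greedy step along $g$ does not change $g\cdot a+(m-b)$. So, by the same lemma, it preserves \eqref{eq:invariant}.

We construct pairs $(a_j,b_j)$ for $0\le j\le q$, starting from $(a,b)$, each obtained from the previous one by finitely many greedy steps. Given $(a_j,b_j)$, put
\[
 R_j=\{a_j>0\},\qquad U_j=\{(x,i):1\le i\le nb_j(x)\},\qquad Z_j=(X\times[p])\setminus U_j.
\]
By \eqref{eq:invariant}, the compact set $(R_j\times\{0\})\cup Z_j$ is covered by finitely many open sets $O_l$ with pairwise disjoint translates $\tau_lO_l\subseteq X\times[p]$.

For a nonempty word $w=(l_1,\dots,l_k)$, put $\tau_w=\tau_{l_k}\cdots\tau_{l_1}$. Let $O_w$ be the open set of $z\in X\times\{0\}$ with $z\in O_{l_1}$, $\tau_{l_1}z\in O_{l_2}$, and so on up to $O_{l_k}$. The sets $\tau_wO_w$ are pairwise disjoint subsets of $X\times[p]$. Indeed, two paths with the same endpoint have the same last letter and the same previous point, and only the initial point of a path lies in sheet $0$.

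Let $E_j$ be the closed set of $x\in R_j$ such that $(x,0)$ lies in none of the sets $O_w\cap\tau_w^{-1}U_j$ with $|w|\le N$. Paths from $E_j\times\{0\}$ stay in $Z_j$ for $N$ steps, so they can be continued. Thus, for each $k\le N$, the sets $O_w$ with $|w|=k$ cover $E_j\times\{0\}$. Hence $N\one_{E_j}\prec p$. Choose a closed neighbourhood $E_j^+$ of $E_j$ with $N\one_{E_j^+}\prec p$. Obtain $(a_{j+1},b_{j+1})$ by making greedy steps along the $\Gamma$-components of all $\tau_w$ with $|w|\le N$.

Now put
\[
 R''=\bigcup_{j<q}E_j^+,\qquad R'=R_q\setminus\bigcup_{j<q}\Int E_j^+.
\]
Then $N\one_{R''}\prec qp$. For each $j<q$, the set $R'\times\{0\}$ is a union of compact subsets of the sets $O_w\cap\tau_w^{-1}U_j$ from round $j$. Their images under the $\tau_w$ are pairwise disjoint. Since $a_{j+1}>0$ on $R'$, the images lie over the set $\{b_j>0=b_{j+1}\}$. These sets are disjoint for different $j$, so $q\one_{R'}\prec p$.

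Finally, let $C$ be closed and disjoint from $R'\cup R''\supseteq R_q$. Run the same greedy steps from $(a\one_C,b)$. By induction, the first function stays below, and the second above, its counterpart in the original run. The final first function is therefore at most $\min(a_q,a\one_C)=0$. Lemma~\ref{lem:rules}(v) gives $a\one_C\prec b$.
\end{proof}

\subsection{A local orientation rule}

Fix $m\ge1$ and a finite symmetric set $H\subseteq\Gamma$. A \emph{ported graph} has its vertices in $\Gamma\times[m]$. Each vertex has three \emph{ports}, numbered $1,2,3$, and each port has a \emph{side}, $0$ or $1$. Some ports are joined in disjoint pairs, called \emph{edges}; the others are \emph{free}. We require that joined ports have opposite sides, and that their vertices $(g,i)$ and $(g',i')$ satisfy $g'g^{-1}\in H$. Loops and parallel edges are allowed and count as cycles. The group $\Gamma$ acts on ported graphs by right translation. Write $N(v,k)$ for the ball of radius $k$ about $v$ in the graph metric.

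The next lemma is a local form of the selection argument in \cite[Section~4]{GL}; compare \cite[Theorem~B]{LMW}. We give a direct proof. On cycles it uses an ordering of a free group, somewhat as in the stackings of \cite{LW}.

\begin{lemma}\label{lem:orient}
There are $r\ge1$ and a rule which selects a port of every vertex $v$ such that no vertex of $N(v,r)$ has a free port, with the following properties.
\begin{enumerate}
\item The selection depends only on $N(v,r)$ with its ports, sides and edges, and it commutes with right translations.
\item Two joined ports are never both selected.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a nonempty finite $F\subseteq\Gamma$ with $|F\cap hF|\ge\frac9{10}|F|$ for all $h\in H$, and put $n=20m|F|$. Call a cycle \emph{short} if its length is at most $2n+3$. Let $d(v)$ be the distance from $v$ to the set of vertices of short cycles. We distinguish three cases.

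\smallskip\noindent
\textbf{Case 1: $d(v)=0$.} The free group on nine generators $t_{p,p'}$, $p,p'\in[3]$, is left-orderable. So it acts faithfully on $\R$ by increasing homeomorphisms \cite{DNR}; fix such an action. An edge crossed from port $p$ on side $0$ to port $p'$ on side $1$ reads the letter $t_{p,p'}$. In the opposite direction it reads the inverse letter. Consecutive edges of a cycle use different ports of their common vertex. Hence a based directed cycle reads a reduced word $s_1,\dots,s_k$, and $s_k\circ\dots\circ s_1$ is not the identity.

A \emph{ladder} for this word is a sequence of reals $y_0,\dots,y_k=y_0$ with $s_i(y_{i-1})<y_i$ for all $i$. By continuity, a ladder exists if $s_k\circ\dots\circ s_1$ moves some point down. So every cycle has a ladder in at least one direction. Fix a ladder for each word of length at most $2n+3$ that admits one.

Let $P(v)$ be the largest value $y_i$ over all short based directed cycles that have a ladder and have $v$ as their $i$-th vertex. Following a cycle which attains the maximum, we find an edge from $v$ to a vertex $w$, reading a letter $s$, with
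\[
 d(w)=0,\qquad s(P(v))<P(w).
\]
Select the first port whose edge has this property. Since $s$ is increasing, the inequality cannot hold for both directions of an edge.

\smallskip\noindent
\textbf{Case 2: $1\le d(v)\le n+1$.} Select the first port leading to a vertex $w$ with $d(w)<d(v)$.

\smallskip\noindent
\textbf{Case 3: $d(v)>n+1$.} Then $N(v,n+1)$ spans a tree. Fix a linear order on $F\times[m]$ and transport it to each tile $T_\gamma=F\gamma\times[m]$. Choose uniformly one of the $|F|$ elements $\gamma$ with $v\in T_\gamma$, and independently choose $k\in[n]$ uniformly. Let $\nu_v$ be the distribution of the first point of $T_\gamma\cap N(v,k)$. Select the first port of $v$ whose branch of the tree has $\nu_v$-measure at most $1/3$.

Suppose that adjacent vertices $v,w$ in this case both select the edge between them. At least $\frac9{10}|F|$ elements $\gamma$ are available to both. For such a $\gamma$, the sets $T_\gamma\cap N(v,k)$ grow at most $m|F|$ times as $k$ increases. Also $N(v,k-1)\subseteq N(w,k)\subseteq N(v,k+1)$. Hence $T_\gamma\cap N(v,k)=T_\gamma\cap N(w,k)$ for all but at most $2m|F|=n/10$ values of $k$. It follows that $|\nu_v(E)-\nu_w(E)|\le1/5$ for every set $E$. But if $E$ is the branch of $v$ containing $w$, then $\nu_v(E)\le1/3$ and $\nu_w(E)\ge2/3$. This is a contradiction.

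\smallskip
In Cases 1 and 2 the selected edge does not increase $d$, and in Case 2 it decreases $d$. So an edge selected at both ends would have both ends in Case 1 or both in Case 3, and we have excluded this. Property (i) holds with $r=3n+6$.
\end{proof}

\section{The three-to-two theorem and its consequences}\label{sec:threetwo}

Lemma~\ref{lem:brick} makes a witness to $3a\prec2b$ single-valued outside a set which is $\prec D$. What remains is a graph. Far from the exceptional set we use Lemma~\ref{lem:orient}, and near it we orient edges towards it.

\subsection{Proof of Theorem~\ref{thm:B}}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Represent $a$ by a compact set $K\subseteq X\times[m]$ and $b$ by an open set $U$. Since $3a\prec2b$, there is a finite indexed family of open sets $O\subseteq X\times[m]$, each with a number $p(O)\in[3]$, a side $c(O)\in\{0,1\}$ and an element $\tau_O\in\Lambda$, such that:
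\begin{itemize}
\item for each $p\in[3]$, the sets with $p(O)=p$ cover $K$;
\item the sets $\tau_OO\times\{c(O)\}$ are pairwise disjoint subsets of $U\times\{0,1\}$.
\end{itemize}

\smallskip\noindent
\textbf{Step 1. Removing the overlaps.} Cover $X\times[m]$ by the complement of $K$ and the sets $O_1\cap O_2\cap O_3$ with $p(O_i)=i$. Lemma~\ref{lem:brick}, with one cover for each sheet, gives a finite closed refinement whose members we call \emph{cells}. The compact set $I$ of points lying in at least two cells satisfies $m_I\prec\one_D$. Choose a compact neighbourhood $I^+$ of $I$ with $m_{I^+}\prec\one_D$, and put $K_0=K\setminus\Int I^+$. It suffices to prove $K_0\prec U$.

For each cell meeting $K$, fix a triple $(O_1,O_2,O_3)$ whose intersection contains it. Let $V$ be the set of points which lie in one such cell and in no other cell. Then $V$ is open, $K_0\subseteq V$, and the triple is locally constant on $V$. The map
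\[
 \phi:V\times[3]\to U\times\{0,1\},\qquad \phi(v,p)=(\tau_{O_p}v,\,c(O_p)),
\]
is a homeomorphism onto an open set. Regard $(v,p)$ as a port of $v$ with side $c(O_p)$. Join two ports if their images are $(u,0)$ and $(u,1)$ for some $u$, and call the remaining ports free. Joined ports are related by an element $\tau_{O'}^{-1}\tau_O$ of $\Lambda$, and nearby ports are joined by the same element.

\smallskip\noindent
\textbf{Step 2. Applying the local rule.} Let $H$ be the set of $\Gamma$-components of the elements $\tau_{O'}^{-1}\tau_O$, and take $r$ from Lemma~\ref{lem:orient}. For $x\in X$, form a ported graph $G_x$ on $\{(g,i):(gx,i)\in V\}$ as follows. If a port of $(gx,i)$ is joined to a port of $(hgx,i')$ by the element $(h,i'-i)$, join the corresponding ports of $(g,i)$ and $(hg,i')$. Then $G_{\gamma x}$ is the right translate of $G_x$ by $\gamma^{-1}$.

Let $V_r$ be the set of $v\in V$ with no free port within $r$ steps. For $v=(x,i)\in V_r$, let $\lambda(v)\in[3]$ be the port selected at $(1_\Gamma,i)$ in $G_x$. By Step 1, the set $V_r$ is open and $\lambda$ is locally constant. By Lemma~\ref{lem:orient}, $\lambda$ never selects two joined ports.

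\smallskip\noindent
\textbf{Step 3. Orienting towards the boundary.} Put $L=r+2$. Choose a continuous $\sigma:V\to[0,L]$ with compact support and with $\sigma=L$ on $K_0$. For $\xi\in C_c(V)$, let $\xi^p(v)$ be the value of $\xi$ at the vertex joined to the port $(v,p)$, or $0$ if that port is free. Then $\xi^p$ is continuous on $V$. Indeed, a compactly supported continuous function on $V\times[3]$, transported by $\phi$ and extended by zero, is continuous on $U\times\{0,1\}$.

Define functions in $C_c(V)$ by
\[
 \delta_0=\sigma,\qquad \delta_{k+1}=\min\{\sigma,\,1+\delta_k^1,\,1+\delta_k^2,\,1+\delta_k^3\}.
\]
Thus $\delta_k(v)$ is the minimum of $j+\sigma(v')$ over walks of length $j\le k$ from $v$ to any $v'$. Here a step through a free port ends the walk, with final value $0$. Since $0\le\sigma\le L$, we have $\delta_L=\delta_{L+1}$; call this function $\delta$. If $\delta(v)>L-\frac12$, then $v\in V_r$. So the sets
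\[
 W_p=\{v:\delta^p(v)<\delta(v)-\tfrac12\}\cup\{v:\delta(v)>L-\tfrac12,\ \lambda(v)=p\}
\]
are open. They cover $K_0$, because for $v\in K_0$ either $\delta(v)=L$ or $\delta(v)=1+\delta^p(v)$ for some $p$.

Suppose that $(v,p)$ and $(v',p')$ are joined, with $v\in W_p$ and $v'\in W_{p'}$. If $v$ satisfies the first condition, then $\delta(v')<\delta(v)-\frac12\le L-\frac12$, and $v'$ satisfies neither. By symmetry both satisfy the second condition, contrary to Step 2. Therefore the first coordinate of $\phi$ is injective on $\bigcup_pW_p\times\{p\}$. Splitting each $W_p$ according to the cells, we obtain $K_0\prec U$.
\end{proof}

\subsection{Comparison in the presence of a sparse set}

We first iterate Theorem~\ref{thm:B} and combine it with Proposition~\ref{prop:remainder}.

\begin{proposition}\label{prop:nine}
Let $f:X\to[0,\infty)$ be continuous and put $D=\{f>0\}$. If $\mu(f)<3\mu(D)$, then $\lfloor f\rfloor\prec9\cdot\one_D$.
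\end{proposition}

\begin{proof}
The hypothesis passes to $X_f$ and the conclusion pulls back. So we may assume that the translates of $f$ separate points. For $c$ usc and $j\ge1$, Theorem~\ref{thm:B} with $b=(2^{j-1}+1)\one_D$ gives
\[
 3^jc\prec(2^j+2)\one_D\quad\Longrightarrow\quad3^{j-1}c\prec(2^{j-1}+2)\one_D.
\]
Consequently, for every $k\ge1$,
\begin{equation}\label{eq:iterate}
 3^kc\prec2^k\one_D\quad\Longrightarrow\quad c\prec3\cdot\one_D.
\end{equation}

Since $D$ is syndetic, $1\prec n\one_D$ for some $n$. Fix an integer $M\ge\max f$. Apply Proposition~\ref{prop:remainder} to $a=\lfloor f\rfloor$ and $b=3\cdot\one_D$, obtaining $p$. Choose $k$ with $2^k\ge pn$ and put $q=3^kM$. Then choose $k'$ with $2^{k'}\ge qpn$ and put $N=3^{k'}M$. By Lemma~\ref{lem:rules}(iii), the resulting sets satisfy
\[
 3^kM\one_{R'}\prec2^k\one_D,\qquad3^{k'}M\one_{R''}\prec2^{k'}\one_D.
\]
By \eqref{eq:iterate} and Lemma~\ref{lem:rules}(iv), there is a closed neighbourhood $R$ of $R'\cup R''$ with $M\one_R\prec6\cdot\one_D$. For $C=X\setminus\Int R$ we have $a\one_C\prec3\cdot\one_D$. Now use $a\le a\one_C+M\one_R$.
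\end{proof}

\begin{proposition}\label{prop:sparse}
Let $A,K\subseteq X$ be closed and let $B\subseteq X$ be open. If $\Int K$ is syndetic and $\mu(A)+9\mu(K)<\mu(B)$, then $A\prec B$.
\end{proposition}

\begin{proof}
Put $\kappa=\inf_\mu\mu(\Int K)>0$. Apply Proposition~\ref{prop:remainder} to $a=\one_A+9\cdot\one_K$ and $b=\one_B$, with $p/q+qp/N<\kappa/3$. By Lemma~\ref{lem:dini}(ii), some closed neighbourhood $R$ of $R'\cup R''$ satisfies $\mu(R)<\kappa/3$. For $C=X\setminus\Int R$ we have
\begin{equation}\label{eq:reserve}
 \one_{A\cap C}+9\cdot\one_{K\cap C}\prec\one_B.
\end{equation}

The open set $(\Int K)\setminus R$ has measure greater than $2\kappa/3$. By Lemma~\ref{lem:dini}(ii), there is a continuous $f_0:X\to[0,1]$ vanishing outside it with $\mu(f_0)>\kappa/3$. Put $D=\{f_0>0\}$. Then $D\subseteq K\cap C$ and $\mu(R)<\mu(D)$. In particular, the translates of $D$ form an $f_0$-open cover. Lemma~\ref{lem:brick} gives closed sets $C_l$ covering $X$ and $g_l\in\Gamma$ with
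\[
 g_lC_l\subseteq D,\qquad\mu\Bigl(\sum_l\one_{C_l}-1\Bigr)\le\mu(D).
\]
The usc function $a_1=\sum_lg_l\cdot\one_{R\cap C_l}$ vanishes outside a compact subset of $D$, and
\[
 \mu(a_1)\le\mu(R)+\mu(D)<2\mu(D).
\]
By Lemma~\ref{lem:dini}(ii) once more, there is a continuous $f_1\ge a_1$ which vanishes outside $D$ and satisfies $\mu(f_1)<2\mu(D)$.

Put $f=f_0+f_1$. Then $\{f>0\}=D$ and $\mu(f)<3\mu(D)$, so Proposition~\ref{prop:nine} gives $a_1\le\lfloor f\rfloor\prec9\cdot\one_D$. By Lemma~\ref{lem:rules}(ii), $\one_R\prec9\cdot\one_D$. Since $D\subseteq K\cap C$, Lemma~\ref{lem:rules}(iii) and \eqref{eq:reserve} yield $\one_{A\cap C}+\one_R\prec\one_B$. Hence $A\prec B$.
\end{proof}

\section{Sparse syndetic sets}\label{sec:sparse}

In this section $\Gamma$ is generated by a finite symmetric set $S\ni1_\Gamma$. Write $|g|$ for word length and $d(x,y)=\inf\{|g|:gx=y\}$.

The idea behind Theorem~\ref{thm:C} is to move a syndetic set through many disjoint levels of $\theta$, increasing its measure only slightly at each move. For a given invariant measure, one of the levels is small, and so the final set is small too.

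\subsection{A weighted distance}

For a continuous $f:X\to[0,1]$ and an integer $R\ge1$, put
\[
 \sigma_{f,R}(x)=\min_{g\in\Gamma}\bigl(|g|+R(1-f(gx))\bigr).
\]

\begin{lemma}\label{lem:distance}
The function $\sigma=\sigma_{f,R}$ takes values in $[0,R]$ and depends continuously on $(f(gx))_{g\in S^R}$. Moreover:
\begin{enumerate}
\item $|\sigma(sx)-\sigma(x)|\le1$ for $s\in S$;
\item if $f(x)=0$ and $\sigma(x)<R$, then $\sigma(sx)=\sigma(x)-1$ for some $s\in S$;
\item $\min\{R,\,d(x,\{f>0\})\}\le\sigma(x)\le d(x,\{f=1\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking $g=1_\Gamma$ shows that $\sigma\le R$, so only $g\in S^R$ matter. Parts (i) and (iii) follow from the definition. In (ii), a minimizer is nontrivial, so it has the form $g=g's$ with $s\in S$ and $|g'|=|g|-1$. Then $\sigma(sx)\le\sigma(x)-1$, and equality holds by (i).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

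\begin{proof}[Proof of Theorem~\ref{thm:C}]
Choose an integer $n>2/\varepsilon$. Put $\alpha_0=0$ and $\alpha_1=3$, and for $0\le i<n$ define
\[
 R_i=2(\alpha_{i+1}-\alpha_i)+n^2+5,\qquad\alpha_{i+2}=\alpha_{i+1}+2R_i+1.
\]
Let $k=2\alpha_{n+1}$. We identify subintervals of $[0,k)$ with arcs of $\R/k\Z$. Call $z$ \emph{good} if all points of $S^{2k}z$ are ascending.

We construct continuous functions $f_0,\dots,f_n:X\to[0,1]$ such that, with $D_i=\{f_i>0\}$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\theta(D_i)\subseteq(\alpha_i,\alpha_{i+1})$;
\item every good point is within distance $k+\alpha_{i+1}$ of $\{f_i=1\}$;
\item $\mu(D_i)<\mu(D_{i-1})+n^{-2}$ if $i\ge1$.
\end{enumerate}
This suffices. By (a), the sets $D_i$ are disjoint. So for each $\mu$ there is $i$ with $\mu(D_i)\le1/n$, and then (c) gives $\mu(D_n)\le2/n<\varepsilon$. By (b), the set $K=\{f_n\ge1/2\}$ has syndetic interior.

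Take $f_0$ equal to $1$ on $\theta^{-1}([1,2])$ and zero outside $\theta^{-1}((0,3))$. From a good point, at most $k$ ascending steps reach $\theta^{-1}([1,2])$, so (b) holds.

Suppose that $f_i$ has been constructed, with $i<n$. Abbreviate
\[
 f=f_i,\quad D=D_i,\quad\alpha=\alpha_i,\quad\beta=\alpha_{i+1},\quad R=R_i,\quad\sigma=\sigma_{f,R},
\]
and put $w=\beta-\alpha$, $u=w+4$ and $t=R-1$. Thus $t-w-u=n^2$.

\smallskip\noindent
\textbf{Step 1. Descents.} By Lemma~\ref{lem:distance}, the following sets are $f$-open and cover $X$:
\begin{align*}
 O_*&=\{\sigma<u\}\cup\{\sigma>t\}\cup D,\\
 O_s&=\{x:\sigma(x)>u-1,\ \sigma(sx)<\sigma(x)-1+1/R\}\qquad(s\in S).
\end{align*}
Apply Lemma~\ref{lem:brick} and merge the closed sets assigned to the same member of this cover. We obtain closed sets $C_*\subseteq O_*$ and $C_s\subseteq O_s$ which cover $X$ and satisfy
\begin{equation}\label{eq:excess}
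 \mu\Bigl(\one_{C_*}+\sum_{s\in S}\one_{C_s}-1\Bigr)\le\mu(D).
\end{equation}
A \emph{descent} is a finite sequence of points in which each step goes from some $x\in C_s$ to $sx$. Length zero is allowed. Each step lowers $\sigma$ by more than $1-1/R$ and by at most $1$, so descents have bounded length. Let $W$ be the set of points of $C_*\cap\{\sigma\le u\}$ at which a descent from $\{\sigma\ge t-w\}$ ends. This set is closed.

\smallskip\noindent
\textbf{Step 2. The measure of $W$.} For an integer $j$ with $u\le j\le t-w$, put $\Sigma_j=\{j\le\sigma<j+1\}$. Let $T$ be the Borel set of endpoints of descents starting in $\Sigma_j$. Every descent in the definition of $W$ meets $\Sigma_j$, so $W\subseteq T\cap C_*$. Also $T\setminus\Sigma_j\subseteq\bigcup_ss(T\cap C_s)$. By invariance and \eqref{eq:excess},
\[
 \mu(T)-\mu(\Sigma_j)\le\sum_{s\in S}\mu(T\cap C_s)\le\mu(T)-\mu(T\cap C_*)+\mu(D).
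\]
Thus $\mu(W)\le\mu(D)+\mu(\Sigma_j)$. The $n^2+1$ sets $\Sigma_j$ are disjoint, so
\begin{equation}\label{eq:W}
 \mu(W)<\mu(D)+n^{-2}.
\end{equation}

\smallskip\noindent
\textbf{Step 3. Locating points of $W$.} Let $z$ be good. By (b), there is $x_0$ with $f(x_0)=1$ and $d(z,x_0)\le k+\beta$. Since $k+\beta+t\le2k$, we can make $t$ ascending steps from $x_0$. They lead to a point $x$ with $\theta(x)\in(\alpha+t,\beta+t)$. As $t+w\le k/2$, the distance from $\theta(x)$ to the arc $(\alpha,\beta)$ is at least $t-w$. Since $\theta$ is Lipschitz, $d(x,D)\ge t-w$. Lemma~\ref{lem:distance}(iii) now gives
\[
 t-w\le\sigma(x)\le t.
\]

Follow a descent from $x$ until it cannot be continued. Let $j$ be its length and $y$ its endpoint; then $y\in C_*$. Steps are made only from points with $\sigma>u-1$, so
\[
 u-2<\sigma(y)\le t-j(1-1/R).
\]
This forces $j<R$, and hence $t-j>u-3=w+1$. Since $\theta$ is Lipschitz,
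\[
 \theta(y)\in(\alpha+t-j,\ \beta+t+j)\subseteq[\beta+1,\beta+2R].
\]
In particular $y\notin D$. As $y\in O_*$ and $\sigma(y)\le t$, we get $\sigma(y)<u$. So $y$ belongs to the closed set
\[
 W'=W\cap\theta^{-1}([\beta+1,\beta+2R]),
\]
and $d(z,y)\le k+\beta+2R\le k+\alpha_{i+2}$.

By \eqref{eq:W} and Lemma~\ref{lem:dini}(ii), the set $W'$ has a closed neighbourhood inside $\theta^{-1}((\alpha_{i+1},\alpha_{i+2}))$ of measure less than $\mu(D)+n^{-2}$ for every $\mu$. Let $f_{i+1}$ be equal to $1$ on $W'$ and zero outside this neighbourhood. Then (a)--(c) hold.
\end{proof}

\section{Comparison and almost finiteness for arbitrary spaces}\label{sec:general}

We now prove comparison in an auxiliary extension to which Theorem~\ref{thm:C} applies, and transfer the result back to $X$.

\subsection{Proof of Theorem~\ref{thm:A}}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $A$ be closed and $B$ open, with $\mu(A)<\mu(B)$. Lemma~\ref{lem:dini}(i) gives a finite $F$ with $\sum_{g\in F}(\one_B-\one_A)(gx)\ge1$ for all $x$. Replacing $\Gamma$ by the subgroup generated by $F$, we may assume that $\Gamma$ has a finite symmetric generating set $S\ni1_\Gamma$ and that
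\[
 \mu(B)-\mu(A)\ge\gamma:=1/|F|.
\]
Take $k$ from Theorem~\ref{thm:C} for $\varepsilon=\gamma/9$.

Starting from $(\one_A,\one_B)$, make greedy steps along all $g\in S^{2k}$. We obtain a closed set $A'$ and an open set $B'$ with
\[
 \mu(B')-\mu(A')\ge\gamma,\qquad A'\cap S^{2k}B'=\varnothing.
\]
By Lemma~\ref{lem:rules}(v), it suffices to prove $A'\prec B'$, and we may assume $A'\neq\varnothing$. Since $B'$ is syndetic, there are a closed set $T\subseteq B'$ and $r\ge1$ with $S^rT=X$. Choose a continuous $h:X\to[0,1]$ equal to $1$ on $A'$ and to $0$ on $S^{2k}T$.

Let $\Gamma$ act on $\Omega=(\R/k\Z)^\Gamma$ by $(g'y)_g=y_{gg'}$. For $y\in\Omega$ and $g\in\Gamma$, consider two closed conditions:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $y_{sg}$ is within distance $1$ of $y_g$ for every $s\in S$;
\item there is $g'\in S^rg$ such that, for every $g''\in S^{2k}g'$, some $s\in S$ satisfies $y_{sg''}=y_{g''}+1$.
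\end{enumerate}
Let $Y_j$ be the set of $y$ satisfying both for all $g\in S^j$. The set $Y=\bigcap_jY_j$ is closed and invariant.

For $L\ge1$, define a continuous equivariant map
\[
 \Theta_L:X\to\Omega,\qquad\Theta_L(x)_g=-\sigma_{h,L}(gx)\bmod k.
\]
We claim that
\begin{equation}\label{eq:approx}
 \Theta_L(A')\subseteq Y_j\qquad\text{whenever }L>j+r+2k.
\end{equation}
Condition (1) is Lemma~\ref{lem:distance}(i). For (2), let $x\in A'$ and $g\in S^j$, and choose $g'\in S^rg$ with $g'x\in T$. If $g''\in S^{2k}g'$, then $h(g''x)=0$ and $\sigma_{h,L}(g''x)\le|g''|<L$. So Lemma~\ref{lem:distance}(ii) applies at $g''x$. This proves \eqref{eq:approx}. In particular, $Y\ne\varnothing$ by compactness.

On $X\times Y$, the map $\theta(x,y)=y_{1_\Gamma}$ satisfies the hypotheses of Theorem~\ref{thm:C}. So there is a closed $K\subseteq X\times Y$ with syndetic interior such that every $\nu\in\cM_\Gamma(X\times Y)$ satisfies
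\[
 \nu(A'\times Y)+9\nu(K)<\nu(A'\times Y)+\gamma\le\nu(B'\times Y).
\]
Proposition~\ref{prop:sparse} gives $A'\times Y\prec B'\times Y$.

Take a witness with compact pieces, and enlarge the pieces inside $X\times\Omega$. We obtain open sets $O_i\subseteq X\times\Omega$ covering $A'\times Y$, and $g_i\in\Gamma$, such that the sets $g_iO_i$ are pairwise disjoint subsets of $B'\times\Omega$. By compactness, the $O_i$ cover $A'\times Y_j$ for some $j$. Fix $L>j+r+2k$. By \eqref{eq:approx}, the preimages of the $O_i$ under the equivariant map $x\mapsto(x,\Theta_L(x))$ cover $A'$. Their translates by the $g_i$ are pairwise disjoint subsets of $B'$. Hence $A'\prec B'$.
\end{proof}

\subsection{The generalized type semigroup}

Ma's semigroup \cite{Ma} consists of the classes $[U]$ of open sets $U\subseteq X\times\Z$ lying in finitely many sheets. Addition is disjoint union, and $[U]\le[U']$ means that every compact subset of $U$ is $\prec U'$.

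\begin{corollary}\label{cor:type}
Let $\Gamma\acts X$ be as in Theorem~\ref{thm:A}.
\begin{enumerate}
\item If $a,b:X\to\Z_{\ge0}$ are bounded, $a$ is usc, $b$ is lsc and $\mu(a)<\mu(b)$, then $a\prec b$.
\item If the projection of $U'$ to $X$ is syndetic and $(n+1)[U]\le n[U']$, then $[U]\le[U']$.
\end{enumerate}
In particular, the semigroup is almost unperforated when the action is minimal.
\end{corollary}

\begin{proof}
For (i), choose $m\ge\max(a+b)$ and apply Theorem~\ref{thm:A} to the action of $\Gamma\times\Z/m\Z$ on $X\times\Z/m\Z$. Its invariant measures are the products of the $\mu\in\cM_\Gamma(X)$ with the uniform measure. For (ii), let $K\subseteq U$ be compact. Then $(n+1)\mu(m_K)\le n\mu(m_{U'})$ and $\mu(m_{U'})>0$, so (i) gives $K\prec U'$.
\end{proof}

\subsection{Almost finiteness and crossed products}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
By \cite[Theorem~6.1]{KS}, a free action of a countably infinite amenable group on a compact metrizable space is almost finite if and only if it has comparison and the small boundary property. Theorem~\ref{thm:A} therefore gives (i).

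By \cite[Theorem~12.4]{Kerr}, the crossed product of a free minimal almost finite action is $\mathcal Z$-stable. Here it is also separable, simple, unital and nuclear. Such an algebra has nuclear dimension at most one by \cite[Theorem~B]{CETWW}, and it has strict comparison by \cite[Corollary~4.6]{Ror}. This proves (ii).
\end{proof}

\end{document}
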